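# ON THE RIEMANN ZETA-FUNCTION AND THE FOUR-DIMENSIONAL DIVISOR PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Delta_4(x)$ be the error term in the asymptotic formula for $\sum_{n\le x}d_4(n)$. We prove unconditionally that
$$\int_1^X\Delta_4^2(x)\,dx=C_4X^{7/4}+O(X^{7/4-1/7000}),$$
and that $x^{-3/8}\Delta_4(x)$ has a limiting distribution. Such results were known for two and three factors only. They follow from a bound for the eighth moment of $\zeta(s)$ on a line to the left of $\Re s=5/8$, which we obtain by combining theorems of Guth–Maynard and de Faveri–Pandey. Applications are given to short intervals and to abelian quartic fields.

## 1. Introduction and statement of results

In [14] A. Ivić studied the analogy between $\zeta(s)$ and the divisor problem through asymptotic formulas for mean squares of error terms. The error term in his Theorem 2 comes from the sum $\sum_{n\le x}d^2(n)$, which is generated by $\zeta^4(s)/\zeta(2s)$. It is therefore tied to the divisor problem for $\zeta^4(s)$. For that problem the mean square formula itself has been missing, and our purpose is to establish it.

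Let $d_k(n)$ be the coefficient of $n^{-s}$ in $\zeta^k(s)$, and put
$$\Delta_k(x)=\sum_{n\le x}d_k(n)-\operatorname*{Res}_{s=1}\frac{\zeta^k(s)x^s}{s}.\tag{1.1}$$
One expects that, for every $k\ge2$,
$$\int_1^X\Delta_k^2(x)\,dx\sim C_kX^{2-1/k},\qquad C_k=\frac1{(4k-2)\pi^2}\sum_{n=1}^\infty\frac{d_k^2(n)}{n^{1+1/k}}.\tag{1.2}$$
H. Cramér [4] proved this for $k=2$ in 1922, and K.-C. Tong [19] proved it for $k=3$ in 1956.

Let $\sigma_k$ be the infimum of those $\sigma\ge\frac12$ for which
$$\int_1^T|\zeta(\sigma+it)|^{2k}\,dt\ll_\varepsilon T^{1+\varepsilon}.\tag{1.3}$$
Throughout, $\varepsilon$ is an arbitrarily small positive number, which may change from line to line. Tong showed that (1.2) holds whenever $\sigma_k<(k+1)/(2k)$. In particular it holds for all $k$ on the Lindelöf hypothesis.

For $k=4$ one needs $\sigma_4<5/8$. In 1981 D.R. Heath-Brown [9] deduced from his twelfth moment estimate [8] that
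$$\sigma_4\le\tfrac58,\qquad \int_1^X\Delta_4^2(x)\,dx\ll_\varepsilon X^{7/4+\varepsilon}.\tag{1.4}$$
This is exactly the borderline, and it gives no asymptotic formula. The same obstacle confines his theorem [10] on the limiting distribution of $x^{-(k-1)/(2k)}\Delta_k(x)$ to $k=2,3$. The present state of these problems is surveyed by W. Zhai [20]. Our main result is

**THEOREM 1.** *We have*
$$\int_1^X\Delta_4^2(x)\,dx=\Bigl(\frac1{14\pi^2}\sum_{n=1}^\infty\frac{d_4^2(n)}{n^{5/4}}\Bigr)X^{7/4}+O\bigl(X^{7/4-1/7000}\bigr).\tag{1.5}$$

It is a consequence of the following improvement of (1.4).

**THEOREM 2.** *For every fixed*
$$\sigma\ge\frac58-\frac{65}{445121}=0.62485\ldots$$
*we have*
$$\int_1^T|\zeta(\sigma+it)|^8\,dt\ll_\varepsilon T^{1+\varepsilon}.\tag{1.6}$$

Once the borderline is passed, the distribution of $\Delta_4(x)$ can be described.

**THEOREM 3.** *There is a probability density $f$, which extends to an entire function, such that for every interval $I$*
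$$\lim_{X\to\infty}\frac1X\operatorname{meas}\bigl\{x\in[1,X]:\ x^{-3/8}\Delta_4(x)\in I\bigr\}=\int_If(u)\,du.\tag{1.7}$$

**Corollary.** *For fixed $0<A\le2$ we have*
$$\int_1^X|\Delta_4(x)|^A\,dx\sim\frac{X^{1+3A/8}}{1+3A/8}\int_{-\infty}^\infty|u|^Af(u)\,du .$$

S. Lester [15] evaluated the variance of $d_k(n)$ in certain short intervals, unconditionally for $k=3$ and on the Lindelöf hypothesis for $k\ge4$. Lester and N. Yesha [16] found a Gaussian law for $k=2$. For $k=4$ we obtain results of both kinds without any hypothesis. Put
$$a=\frac1{15!}\prod_p\Bigl(1-\frac1p\Bigr)^9\Bigl(1+\frac9p+\frac9{p^2}+\frac1{p^3}\Bigr),$$
so that, as is well known,
$$\sum_{n\le y}d_4^2(n)\sim a\,y\log^{15}y.\tag{1.8}$$

**THEOREM 4.** *Let $U=U(X)\to\infty$ with $U\le X^{1/7000}$, and put*
$$D(x)=x^{-3/8}\bigl\{\Delta_4(x+x^{3/4}/U)-\Delta_4(x)\bigr\},\qquad B^2=\frac{a\,(4\log U)^{15}}{U}.$$
*Then*
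$$\frac1X\int_X^{2X}D^2(x)\,dx\sim B^2.\tag{1.9}$$
*If also $\log U=o(\log X)$, then the distribution of $D(x)/B$ on $[X,2X]$ tends to the standard normal distribution.*

For the mean square formula, a single factor $\zeta(s)$ among the four is enough.

**THEOREM 5.** *There is an absolute constant $\delta>0$ with the following property. Let $K$ be an abelian number field of degree four, and let $\Delta_K(x)$ be the error term in the count of the ideals of $K$ of norm at most $x$. Then, with a constant $C_K>0$,*
$$\int_1^X\Delta_K^2(x)\,dx=C_KX^{7/4}+O_K\bigl(X^{7/4-\delta}\bigr).\tag{1.10}$$

We describe the proof of Theorem 2. Let $Z_N(t)$ be the part $N<n\le2N$ of the series for $\zeta(\frac12+it)$. The first bound in (1.4) amounts to
$$\int_T^{2T}|Z_N(t)|^8\,dt\ll_\varepsilon T^{1+\varepsilon}N.$$
The classical estimates fail to improve this in two situations:

1. $|Z_N|\approx N^{1/4}$, with $T^{2/5}\le N\le T^{1/2}$;
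2. $|Z_N|\approx(T/N)^{1/4}$, with $N\le T^{1/2}$ close to $T^{1/2}$.

The two meet at $N=T^{1/2}$, $|Z_N|=T^{1/8}$. The work of L. Guth and J. Maynard [6] removes the first situation away from this point. For that we need their estimate for long polynomials as well as their main theorem. The new moment bounds of A. de Faveri and M. Pandey [5] remove the second situation and the common point.

The deep work is thus in [5] and [6], and our theorems depend on both; [5] is a recent preprint. What is added here is that the two together cover every critical case. The passage from Theorem 2 to Theorem 1 is Tong's. The proof of Theorem 3 follows the scheme of Heath-Brown [10], and that of Theorem 4 follows Hughes–Rudnick [11] and Lester–Yesha [16].

The method does not reach $k=5$, nor does it improve the pointwise bound $\Delta_4(x)\ll_\varepsilon x^{1/2+\varepsilon}$. It does not bear on the conjecture $R(T)\ll_\varepsilon T^{1/2+\varepsilon}$ of [14].

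## 2. The necessary lemmas

We begin with the moment bounds. Put
$$\eta=\frac{520}{445121}=0.001168\ldots\,.$$

**LEMMA 1.** *We have*
$$\int_0^T|\zeta(\tfrac12+it)|^6\,dt\ll_\varepsilon T^{37/30+\varepsilon},\qquad\int_0^T|\zeta(\tfrac12+it)|^{12}\,dt\ll_\varepsilon T^{2-\eta+\varepsilon}.\tag{2.1}$$
*If $L(s)$ is $\zeta(s)$ or a fixed Dirichlet $L$-function, then*
$$\int_0^T|L(\tfrac12+it)|^4\,dt\ll_\varepsilon T^{1+\varepsilon},\qquad\int_0^T|L(\tfrac12+it)|^{12}\,dt\ll_\varepsilon T^{2+\varepsilon}.\tag{2.2}$$

The bounds (2.1) are due to de Faveri and Pandey [5]; the second is their Theorem 10.1. In (2.2) the first bound is classical, and the second is due to Heath-Brown [8] and T. Meurman [17].

**LEMMA 2.** *Let $1\le M\ll T$, $|b_n|\le1$ and $W>0$. Suppose that*
$$\Bigl|\sum_{M<n\le2M}b_nn^{-it}\Bigr|\ge W$$
*at $R$ points $t\in[T,2T]$ whose mutual distances are at least $1$. Then*
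$$R\ll_\varepsilon T^\varepsilon\bigl(M^2W^{-2}+TM^4W^{-6}\bigr),\tag{2.3}$$
$$R\ll_\varepsilon T^\varepsilon\bigl(M^2W^{-2}+M^{18/5}W^{-4}+TM^{12/5}W^{-4}\bigr).\tag{2.4}$$
*If $T^{5/6}\le M\le T$ and $W=M^\alpha$ with $\alpha\ge7/10$, then also*
$$R\ll_\varepsilon T^\varepsilon\bigl(M^{2-2\alpha}+T^{1/2}M^{3-4\alpha}+T^{(30\alpha-21)/5}M^{(46-60\alpha)/5}\bigr).\tag{2.5}$$

Here (2.3) is M.N. Huxley's form [12] of the Halász–Montgomery estimate. The bounds (2.4) and (2.5) are Theorem 1.1 and Proposition 12.1 of Guth and Maynard [6]. They are stated there for points in $[0,T]$, and a translation only changes the arguments of the $b_n$.

Next comes Tong's theorem [19], in the general form given by X. Cao, Y. Tanigawa and W. Zhai [2] (see also [20, Section 3.3]). We need it for degree four.

**LEMMA 3.** *Let $F(s)=\sum a(n)n^{-s}$ be $\zeta^4(s)$ or the Dedekind zeta-function of a quartic field, and let*
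$$\Delta_F(x)=\sum_{n\le x}a(n)-\operatorname*{Res}_{s=1}\frac{F(s)x^s}{s}.$$
*Suppose that $\int_1^T|F(\sigma+it)|^2\,dt\ll_\varepsilon T^{1+\varepsilon}$ for some $\frac12\le\sigma<\frac58$. Then*
$$\int_1^X\Delta_F^2(x)\,dx=C_FX^{7/4}+O_\varepsilon\bigl(X^{2-\frac{3-4\sigma}{7-8\sigma}+\varepsilon}\bigr),\tag{2.6}$$
*where $C_F>0$. For $F=\zeta^4$ we have $C_F=C_4$.*

For $\sigma=\frac58-e$ the exponent in (2.6) equals $\frac74-\frac e{1+4e}+\varepsilon$.

We shall also use Voronoï's formula after three integrations, when its series converges absolutely (see [3] and [7]). Write
$$\vartheta_n(x)=8\pi(nx)^{1/4}+\tfrac14\pi.$$

**LEMMA 4.** *For $x\ge1$,*
$$\frac12\int_0^x(x-y)^2\Delta_4(y)\,dy=\frac{x^3}{96}-\frac{x^{21/8}}{16\pi^4}\sum_{n=1}^\infty\frac{d_4(n)}{n^{11/8}}\sin\vartheta_n(x)+O(x^{19/8}).\tag{2.7}$$

The next lemma relates an $L$-function to its dyadic pieces. Let $L(s)=\sum\chi(n)n^{-s}$ be $\zeta(s)$ or a fixed Dirichlet $L$-function, and fix $\sigma\ge\frac12$. For $N=1,2,4,\ldots$ put
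$$Z_N(t)=\sum_{N<n\le2N}\chi(n)n^{-1/2-it}(N/n)^{\sigma-1/2}.$$
Clearly $|Z_N(t)|\le N^{1/2}$. We use the norm
$$\|g\|_p=\Bigl(\frac1T\int_T^{2T}|g(t)|^p\,dt\Bigr)^{1/p}.$$

**LEMMA 5.** *For fixed $p\ge1$ we have*
$$\|L(\sigma+it)\|_p\ll1+\sum_{N\ll T}N^{1/2-\sigma}\|Z_N\|_p,\tag{2.8}$$
*where $N$ runs over powers of $2$. For $N\ll T$ we have*
$$\int_T^{2T}|Z_N(t)|^p\,dt\ll_\varepsilon T^\varepsilon\Bigl(T+\int_{T/2}^{3T}|L(\tfrac12+it)|^p\,dt\Bigr).\tag{2.9}$$

**Proof.** Let $x\asymp T$ be a power of $2$ which exceeds a suitable constant multiple of $T$. For $T\le t\le2T$,
$$L(\sigma+it)=\sum_{n\le x}\chi(n)n^{-\sigma-it}+O(1).$$
For $\zeta(s)$ this is [18, Theorem 4.11], and the same proof applies to each residue class. Minkowski's inequality now gives (2.8).

By partial summation, $|Z_N(t)|$ is at most the maximum of
$$\Bigl|\sum_{y_0<n<y}\chi(n)n^{-1/2-it}\Bigr|,\qquad y_0=N+\tfrac12,$$
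over half-integers $y\in(y_0,2N+\frac12]$. By Perron's formula, with $c=\frac12+1/\log T$, the sum equals
$$\frac1{2\pi i}\int_{c-iT/2}^{c+iT/2}L(\tfrac12+it+w)\,\frac{y^w-y_0^w}{w}\,dw+O(1).$$
Move the segment to $\Re w=0$. No pole is crossed, because $t\ge T$. By the convexity bound, the horizontal sides contribute $O(N^{1/2}T^{-3/4+\varepsilon})=O(1)$. Hence
$$Z_N(t)\ll1+\int_{-T/2}^{T/2}|L(\tfrac12+it+iu)|\,\frac{du}{1+|u|},$$
and (2.9) follows from Minkowski's inequality. ∎

The last lemma concerns the frequencies in (2.7). Every $n$ is uniquely of the form $qm^4$ with $q$ free of fourth powers.

**LEMMA 6.** *The numbers $q^{1/4}$, with $q$ free of fourth powers, are linearly independent over $\mathbb Q$. If $n_1,\ldots,n_j\le N$ and $\beta=\pm n_1^{1/4}\pm\cdots\pm n_j^{1/4}\ne0$, then*
$$|\beta|\gg_jN^{-4^j}.$$

**Proof.** The first statement is Besicovitch's theorem [1]. For the second, $\beta$ is a non-zero algebraic integer of degree at most $4^j$. Its conjugates have modulus at most $jN^{1/4}$, and its norm has modulus at least $1$. ∎

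## 3. Proof of Theorems 1 and 2

In this section $L(s)=\zeta(s)$. We shall prove that
$$\int_T^{2T}|Z_N(t)|^8\,dt\ll_\varepsilon T^{1+\varepsilon}N^{1-\eta}\qquad(1\le N\ll T).\tag{3.1}$$
By (2.9), the bounds of Lemma 1 hold with $Z_N(t)$ in place of $\zeta(\frac12+it)$.

Suppose first that $N\ge T^{49/100}$. By Hölder's inequality and (2.1),
$$\int_T^{2T}|Z_N|^8\,dt\le\Bigl(\int_T^{2T}|Z_N|^6\,dt\Bigr)^{2/3}\Bigl(\int_T^{2T}|Z_N|^{12}\,dt\Bigr)^{1/3}\ll_\varepsilon T^{1+22/45+\varepsilon}.$$
Since $\frac{22}{45}<0.489<\frac{49}{100}(1-\eta)$, this gives (3.1).

From now on let $N<T^{49/100}$. Put $V_0=N^{(1-\eta)/4}$, and let $m(V)$ be the measure of the set of $t\in[T,2T]$ with $|Z_N(t)|>V$.

By the fourth moment bound, the set where $|Z_N|\le V_0$ contributes to (3.1) at most
$$V_0^4\int_T^{2T}|Z_N|^4\,dt\ll_\varepsilon T^{1+\varepsilon}N^{1-\eta}.$$
The remaining values of $|Z_N|$ fall into $O(\log T)$ dyadic ranges. It therefore suffices to show that
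$$V^8m(V)\ll_\varepsilon T^{1+\varepsilon}N^{1-\eta}\qquad(V_0\le V\le N^{1/2}).\tag{3.2}$$

We apply Lemma 2 to the square of $Z_N$. We have
$$NZ_N^2(t)=\sum_{N^2<n\le4N^2}c(n)n^{-it},\qquad|c(n)|\le d(n).$$
Let $G=\max_{n\le4N^2}d(n)\ll_\varepsilon T^\varepsilon$. For one of the two values $M=N^2$, $M=2N^2$, we have
$$\Bigl|\sum_{M<n\le2M}\frac{c(n)}Gn^{-it}\Bigr|\ge W,\qquad W=\frac{NV^2}{2G},\tag{3.3}$$
on a set of measure at least $m(V)/2$. This set contains at least $m(V)/4$ points whose mutual distances are at least $1$. We claim that
$$V^8m(V)\ll_\varepsilon T^\varepsilon\bigl(N^2V^4+TN^{1-\eta}\bigr).\tag{3.4}$$

If $N\le T^{5/12}$, then (2.4) gives
$$V^8m(V)\ll_\varepsilon T^\varepsilon\bigl(N^2V^4+N^{16/5}+TN^{4/5}\bigr).$$
In this range $N^{16/5}\le TN^{4/5}\le TN^{1-\eta}$, so (3.4) holds.

If $T^{5/12}<N<T^{49/100}$, write
$$N=T^\nu,\qquad V=N^{1/4+\rho},\qquad -\tfrac14\eta\le\rho\le\tfrac14.$$
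Then $T^{5/6}\le M\le T$ for large $T$. Also $W=M^\alpha$ with $\alpha=\frac34+\rho+O(\varepsilon)$, so that $\alpha\ge\frac7{10}$. Thus (2.5) applies.

Its first two terms contribute $N^2V^4$ and $T^{1/2}N^2$ to $V^8m(V)$, apart from a factor $T^\varepsilon$. We have $T^{1/2}N^2\le TN^{1-\eta}$, because $\nu(1+\eta)<\frac12$. The third term contributes $T^{\kappa+\varepsilon}$, where
$$\kappa=\Bigl(\frac3{10}+6\rho\Bigr)+\nu\Bigl(\frac25-24\rho\Bigr)+\nu(2+8\rho)=\frac3{10}+\frac{12}5\nu-(16\nu-6)\rho.$$
Here $0<16\nu-6<2$ and $\rho\ge-\eta/4$. Hence
$$\kappa-1-(1-\eta)\nu\le\frac75\nu-\frac7{10}+\eta\Bigl(\nu+\frac12\Bigr)\le0.686-0.7+\eta<0.$$
This proves (3.4) in the second range as well.

It remains to deal with the term $N^2V^4$ in (3.4). By the twelfth moment bound in (2.1),
$$V^8m(V)\ll_\varepsilon T^{2-\eta+\varepsilon}V^{-4}.\tag{3.5}$$
The smaller of two numbers is at most their geometric mean, and $N\le T^{1/2}$. Therefore
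$$\min\bigl(N^2V^4,\ T^{2-\eta}V^{-4}\bigr)\le NT^{1-\eta/2}\le TN^{1-\eta}.$$
So (3.4) and (3.5) give (3.2), and (3.1) is proved.

By (2.8) and (3.1),
$$\|\zeta(\sigma+it)\|_8\ll_\varepsilon1+T^\varepsilon\sum_{N\ll T}N^{1/2-\sigma+(1-\eta)/8}\ll_\varepsilon T^\varepsilon,$$
provided that $\sigma\ge\frac58-\frac\eta8$. Since $\eta/8=65/445121$, summation over dyadic ranges of $t$ gives Theorem 2.

Now apply Lemma 3 with $F=\zeta^4$ and $\sigma=\frac58-e$, where $e=65/445121$. We have
$$\frac e{1+4e}=\frac{65}{445381}>\frac1{7000},$$
and Theorem 1 follows. ∎

## 4. Proof of Theorem 3

We first show that Theorem 1 forces Voronoï's series to converge to $\Delta_4(x)$ in mean square. Put
$$\Psi(x,N)=\frac{x^{3/8}}{2\pi}\sum_{n\le N}d_4(n)n^{-5/8}\cos\vartheta_n(x).$$
We claim that, for $1\le N\le X^{1/10}$,
$$\int_X^{3X}|\Delta_4(x)-\Psi(x,N)|^2\,dx\ll X^{7/4}\bigl(N^{-1/4}\log^{15}(2N)+X^{-1/7000}\bigr).\tag{4.1}$$

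Fix a smooth function $w\ge0$ which is supported in $[\frac12,4]$ and equals $1$ on $[1,3]$. Put
$$J=\frac1{8\pi^2}\int w(x/X)x^{3/4}\,dx,\qquad\Sigma(N)=\sum_{n\le N}d_4^2(n)n^{-5/4}.$$
Theorem 1 and an integration by parts give
$$\int w(x/X)\Delta_4^2(x)\,dx=J\,\Sigma(\infty)+O(X^{7/4-1/7000}).\tag{4.2}$$

Let $n\le N$ and $m\ge1$. Then $|m^{1/4}\pm n^{1/4}|\gg N^{-3/4}$, except when $m=n$ and the minus sign is taken. Outside this exceptional case, repeated integration by parts gives
$$\int w(x/X)x^{3/4}\exp\bigl(i\vartheta_m(x)\pm i\vartheta_n(x)\bigr)\,dx\ll X^{-10}.\tag{4.3}$$
Consequently
$$\int w(x/X)\Psi^2(x,N)\,dx=J\,\Sigma(N)+O(1).\tag{4.4}$$

For the mixed term put $\Phi(x)=w(x/X)\Psi(x,N)$. Since $\vartheta_n'(x)=2\pi n^{1/4}x^{-3/4}$, we have
$$\Phi'''(x)=4\pi^2w(x/X)x^{-15/8}\sum_{n\le N}d_4(n)n^{1/8}\sin\vartheta_n(x)+O(X^{-17/8}N).$$
In particular $\Phi'''(x)\ll X^{-15/8}N^2$.

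Let $P(x)$ be the left side of (2.7) minus $x^3/96$. Three integrations by parts give
$$\int\Delta_4(x)\Phi(x)\,dx=\frac1{16}\int\Phi(x)\,dx-\int P(x)\Phi'''(x)\,dx.$$
The first term on the right is $O(X^{11/8}N)$. In the second, insert Lemma 4 and the formula for $\Phi'''$. The error terms contribute $O(X^{3/2}N^2)$, and the main terms give
$$\frac1{4\pi^2}\sum_{m=1}^\infty\sum_{n\le N}d_4(m)d_4(n)m^{-11/8}n^{1/8}\int w(x/X)x^{3/4}\sin\vartheta_m(x)\sin\vartheta_n(x)\,dx.$$
The sum over $m$ converges absolutely, so (4.3) yields
$$\int w(x/X)\Delta_4(x)\Psi(x,N)\,dx=J\,\Sigma(N)+O(X^{17/10}).\tag{4.5}$$

From (4.2), (4.4) and (4.5) we obtain
$$\int w(x/X)\,|\Delta_4(x)-\Psi(x,N)|^2\,dx=J\bigl(\Sigma(\infty)-\Sigma(N)\bigr)+O(X^{7/4-1/7000}).$$
By (1.8) we have $\Sigma(\infty)-\Sigma(N)\ll N^{-1/4}\log^{15}(2N)$, and (4.1) follows.

Now let $\theta_q$ be independent random variables, uniform on $[0,1]$ and indexed by the integers $q$ free of fourth powers. Put
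$$Y_q=\frac1{2\pi}\sum_{m=1}^\infty\frac{d_4(qm^4)}{(qm^4)^{5/8}}\cos\bigl(2\pi m\theta_q+\tfrac14\pi\bigr),\qquad Y=\sum_qY_q.$$
The series for $Y$ converges in mean square. Let $Y^{(N)}$ be its part with $qm^4\le N$.

Fix $N$, and choose $x$ uniformly in $[X,2X]$. By Lemma 6 and Weyl's criterion, the point $(4q^{1/4}x^{1/4})_{q\le N}$ becomes uniformly distributed modulo $1$ as $X\to\infty$. Hence $x^{-3/8}\Psi(x,N)$ tends in distribution to $Y^{(N)}$.

Letting $N\to\infty$ and using (4.1), we see that $x^{-3/8}\Delta_4(x)$ tends in distribution to $Y$. By dyadic decomposition the same holds on $[1,X]$.

It remains to study the law of $Y$. For prime $q$ we have
$$\mathbb EY_q=0,\qquad|Y_q|\le c_1q^{-5/8},\qquad\mathbb EY_q^2\gg q^{-5/4}.$$
If $c_1|\xi|q^{-5/8}\le1$, Taylor's formula gives
$$|\mathbb Ee^{i\xi Y_q}|\le1-\tfrac13\xi^2\,\mathbb EY_q^2.$$
We multiply over these primes and bound all other factors by $1$. For large $|\xi|$ this gives
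$$|\mathbb Ee^{i\xi Y}|\le\exp\bigl(-c_2|\xi|^{8/5}/\log|\xi|\bigr)\qquad(c_2>0).$$
By Fourier inversion, $Y$ has a density $f$ which extends to an entire function. This proves Theorem 3. ∎

For $A<2$ the Corollary follows by partial summation, since Theorem 1 makes $|x^{-3/8}\Delta_4(x)|^A$ uniformly integrable. For $A=2$ it is Theorem 1, because $\mathbb EY^2=\Sigma(\infty)/(8\pi^2)$.

## 5. Proof of Theorem 4

Take $N=U^5$, so that $N\le X^{1/1400}$. For $X\le x\le2X$ put $x_1=x+x^{3/4}/U$. Then $x_1\in[X,3X]$ and $dx_1/dx\ge1$.

By (4.1), replacing $\Delta_4$ by $\Psi(\,\cdot\,,N)$ in $D(x)$ produces an error whose mean square over $[X,2X]$ is
$$\ll U^{-5/4}\log^{15}U+X^{-1/7000}=o(B^2).\tag{5.1}$$
Moreover
$$x_1^{3/8}=x^{3/8}\bigl(1+O(X^{-1/4})\bigr),\qquad\vartheta_n(x_1)=\vartheta_n(x)+\frac{2\pi n^{1/4}}U+O(n^{1/4}X^{-1/4}).$$
It follows that
$$x^{-3/8}\{\Psi(x_1,N)-\Psi(x,N)\}=S(x)+O(NX^{-1/4}),\tag{5.2}$$
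where
$$S(x)=\sum_{n\le N}\gamma_n\sin\Bigl(\vartheta_n(x)+\frac{\pi n^{1/4}}U\Bigr),\qquad\gamma_n=-\frac{d_4(n)}{\pi n^{5/8}}\sin\frac{\pi n^{1/4}}U.$$
By (5.1) and (5.2), it suffices to prove the theorem with $S(x)$ in place of $D(x)$.

Let $S^*=\sum_qS_q$ be the random variable obtained from $S(x)$ by replacing $\vartheta_{qm^4}(x)$ with $2\pi m\theta_q+\frac14\pi$. The $S_q$ are independent and have mean zero.

For fixed $j$, expand $S^j(x)$ into exponentials $\exp(8\pi i\beta x^{1/4})$, with $\beta$ as in Lemma 6. By the first part of that lemma, the terms with $\beta=0$ add up to $\mathbb E(S^*)^j$. The other terms are estimated by its second part and the first derivative test [13, Lemma 2.1]. This gives
$$\frac1X\int_X^{2X}S^j(x)\,dx=\mathbb E(S^*)^j+O_j\bigl(N^{4^j+j}X^{-1/4}\bigr).\tag{5.3}$$

By (1.8), partial summation and the substitution $n=(Uu)^4$,
$$\mathbb E(S^*)^2=\frac12\sum_{n\le N}\gamma_n^2\sim\frac{a(4\log U)^{15}}{2\pi^2}\cdot\frac4U\int_0^\infty\frac{\sin^2\pi u}{u^2}\,du=B^2.$$
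For $j=2$ the error term in (5.3) is $o(B^2)$, and (1.9) follows.

Now suppose that $\log U=o(\log X)$. Then the error term in (5.3) is $o(B^j)$ for every fixed $j$. Using $|\sin z|\le|z|^{3/4}$ and $d_4(n)\ll n^{1/100}$, we have, uniformly in $q$,
$$|S_q|\ll U^{-3/4}\sum_{m=1}^\infty(qm^4)^{-7/16+1/100}\ll U^{-3/4}=o(B).$$
For $j\ge3$ the $j$-th cumulant of $S^*/B$ is therefore
$$\ll_jB^{-j}\sum_q\mathbb E|S_q|^j\ll_j\bigl(U^{-3/4}/B\bigr)^{j-2}=o(1).$$
So the moments of $S^*/B$, and by (5.3) those of $S(x)/B$, tend to the moments of the standard normal distribution. Since that distribution is determined by its moments, Theorem 4 is proved. ∎

## 6. Proof of Theorem 5

We have $\zeta_K(s)=\zeta(s)L_1(s)L_2(s)L_3(s)$, where the $L_i$ are Dirichlet $L$-functions. Implied constants may now depend on $K$.

First we show that the polynomials $Z_N$ attached to any $L_i$ satisfy
$$\|Z_N\|_8^8\ll_\varepsilon T^\varepsilon N\qquad(1\le N\ll T).\tag{6.1}$$
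For $N\ge T^{1/2}$ this follows from (2.2), (2.9) and the Cauchy–Schwarz inequality.

For $N<T^{1/2}$ we argue as in Section 3, with $V_0=N^{1/4}$. The set where $|Z_N|\le V_0$ is again handled by the fourth moment. For $V\ge V_0$, we apply (2.3) to (3.3) and also use the twelfth moment bound in (2.2). These give
$$V^8m(V)\ll_\varepsilon T^\varepsilon\min\bigl(N^2V^4+TN^2V^{-4},\ T^2V^{-4}\bigr)\ll_\varepsilon T^{1+\varepsilon}N,$$
and (6.1) follows.

The saving in (3.1) allows us to take a moment of $\zeta(s)$ slightly above the eighth. In return we need only moments of the $L_i$ slightly below the eighth. Put
$$p=8+\eta,\qquad r=\frac{6p}{p-2},$$
so that $4<r<8$ and $2/p+6/r=1$.

For $\zeta(s)$, the bound $|Z_N|\le N^{1/2}$ and (3.1) give
$$\|Z_N\|_p^p\ll_\varepsilon T^\varepsilon N^{1-\eta/2}.$$
For $L_i(s)$, Hölder's inequality between the fourth moment and (6.1) gives
$$\|Z_N\|_r^r\ll_\varepsilon T^\varepsilon N^{r/4-1}.$$
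Now set
$$\sigma=\frac12+\max\Bigl(\frac{1-\eta/2}{8+\eta},\ \frac14-\frac1r\Bigr).$$
This number is less than $5/8$ and does not depend on $K$. By (2.8),
$$\|\zeta(\sigma+it)\|_p\ll_\varepsilon T^\varepsilon,\qquad\|L_i(\sigma+it)\|_r\ll_\varepsilon T^\varepsilon\quad(i=1,2,3).$$
Hölder's inequality yields $\|\zeta_K(\sigma+it)\|_2\ll_\varepsilon T^\varepsilon$, and Theorem 5 follows from Lemma 3. ∎
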